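\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\title{Markov's theorem in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Markov's theorem for oriented PL links of any dimension $n$ and any
codimension at least two. Two closed braids are isotopic if and only if they
are related by braid isotopies and a single move, the $(n-1)$--fold suspension
of the classical stabilization. The theorem also holds in link complements.
For surfaces in $\R^4$ we then prove a purely algebraic version: two systems
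of half twists describe isotopic surfaces if and only if they are related by
Hurwitz moves, conjugation and stabilization.
\end{abstract}

\section{Overview}

Alexander \cite{A} showed that every oriented link in $\R^3$ is isotopic to a
closed braid. By Markov's theorem \cite{Ma,B} this closed braid is unique up
to braid isotopy and stabilization. Lambropoulou and Rourke \cite{LR} found a
local proof, which gives a one-move theorem and carries over to knot
complements.

Closed braids make sense in every dimension. An oriented $n$--manifold in
$\R^{n+2}$ is a closed braid if projection from a fixed line makes it a
branched cover of $S^n$. Alexander's theorem was extended to $n=2$ by Viro and
Kamada (see \cite{K1,K2}). Kolay \cite{Ko} proved it in the PL category for
$n=3$, and for $n$--manifolds in $\R^N$ when $2N\ge 3n+2$. Markov's theorem
was extended to $n=2$ by Kamada \cite{K1,K2}. We know of no Markov theorem for
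$n\ge3$.

Our first result is a PL Markov theorem for all $n$, and it needs only one
move. Write a simplex of the closed braid as a join $\partial\tau*[a,d]$,
where $\tau$ is a facet and $d$ is an interior point of $\tau$. The
\emph{$L$--move} replaces the segment $[a,d]$ by a path of three edges which
makes one more turn round the axis. In \S4 we show that closed braids, modulo
braid isotopy and $L$--moves, correspond bijectively to isotopy classes of
links (Theorem~\ref{main}). The same holds in the complement of a link, and in
every higher codimension.

Our second result concerns surfaces. A closed surface braid with simple branch
points is described by a sequence of half twists with product $1$. Kamada's
theorem allows braid isotopies through non-simple braids. Its algebraic form
therefore involves fission and fusion of entries, as well as Hurwitz moves,
conjugation and stabilization, and it leaves the class of half twists; see
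\cite{K2,SY}. In \S5 we prove that \emph{the last three moves suffice}
(Theorem~\ref{simple}). Matumoto \cite{Mt} uses a related Markov-type
statement for singular surface braids, which he attributes to Kamada, but we
know of no published proof of Theorem~\ref{simple}. We do not prove a version
for simple braids when $n\ge3$.

The plan of both proofs comes from \cite{LR}: define a braiding process, show
that its result does not depend on the choices, and then follow an isotopy.
The braiding uses the sawteeth of \cite{B}, whose higher dimensional forms
appear in \cite{K2,Ko}. Three points make the plan work in general. A counting
argument finds sawteeth without looking at the multiple points of a diagram.
Sawteeth on different cells can be chosen to commute. Finally, the branching
which appears when a cell is cut, or changes sign, can be shrunk by a braid
isotopy to the boundary of a small simplex.

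\section{Closed braids, isotopy and the $L$--move}

Until \S5 we work in the PL category \cite{RS}, with $n\ge1$. Write
$\R^{n+2}=\R^{n+1}\times\R$ and let $\pi$ be the projection onto the subspace
$\R^{n+1}$. The \emph{axis} is $A=\ker\pi$, and
$\rho=\pi/|\pi|\colon\R^{n+2}\setminus A\to S^n$. A \emph{link} is a non-empty
closed oriented locally flat $n$--manifold $M\subset\R^{n+2}$.

A \emph{flat} is an affine subspace of dimension $n$, and a \emph{cell} is a
convex polytope of dimension $n$. A \emph{dissection} is a finite
decomposition into cells with disjoint interiors. An oriented simplex
$[v_0,\dots,v_n]$ is \emph{positive}, \emph{negative} or \emph{degenerate}
according as $\det(\pi v_0,\dots,\pi v_n)$ is positive, negative or zero. This
depends only on its oriented flat, so the terms apply to cells of $M$. A link
is \emph{generic} if it has no degenerate cell, and is a \emph{closed braid}
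if all its cells are positive. Its \emph{degree} is the degree of $\rho|M$.

An \emph{isotopy} is a continuous family $h_t$ of PL homeomorphisms of
$\R^{n+2}$, supported in a compact set, with $h_0=\mathrm{id}$. By the
Alexander trick, links are isotopic in this sense exactly when they are PL
ambient isotopic. We call $h_t$ a \emph{braid isotopy} of $M$ if every
$h_t(M)$ is a closed braid.

We shall use two kinds of isotopy. The linear embeddings of a finite complex
form an open subset of the space of positions of its vertices; we refer to
this fact as \emph{openness}. A \emph{linear isotopy} is a path of linear
embeddings of a triangulation of $M$. It remains linear on any subdivision, so
linear isotopies can be composed. It is induced by an isotopy: locally in
time, extend a subdivision of the image to a triangulation of a large cube and
move the vertices. The second kind allows the combinatorial type to change.

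\begin{lem}\label{graph}
Let $c$ be a cell of a link $M$, with flat $E$, let $P$ be a linear complement
of $E$, and let $Z$ be a compact polyhedron with $Z\cap M=c$. Let
$\psi_t\colon E\to P$, $0\le t\le1$, be PL maps which vanish outside $c$,
depend continuously on $t$ and have a common Lipschitz constant. Suppose that
$[x,x+\psi_t(x)]\subset Z$ for $x\in c$. Then the links $M_t$ obtained by
replacing $c$ by $\{x+\psi_t(x):x\in c\}$ are the stages of an isotopy,
supported in any given neighbourhood of $Z$.
\end{lem}

\begin{proof}
Use coordinates $(x,y)\in E\times P$ and the maximum norm. Let $Y$ be the
closure of $M\setminus c$. On $Z$ the distances to $Y$ and to $\partial c$ are
PL functions with the same zero set, so they are comparable. Also
$|\psi_t(x)|$ is at most a constant times the distance from $x$ to
$\partial c$. Hence a large integer $k$ has the following property: if
$v=\psi_t(x)/k\ne0$ and $y$ is within $2|v|$ of the segment $[0,kv]$, then
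$(x,y)\notin Y$. For $0\le j<k$ put
\[
 g_{j,t}(x,y)=(x,\,y+[v]_r),\qquad r=\max\{0,\ |v|-\tfrac12|y-jv|\},
\]
where $[v]_r$ is obtained by truncating each coordinate of $v$ to $[-r,r]$.
The added term is PL, and is $\frac12$--Lipschitz in $y$. So $g_{j,t}$ is a PL
homeomorphism. It fixes $Y$ and takes $(x,jv)$ to $(x,(j+1)v)$. Thus
$g_t=g_{k-1,t}\cdots g_{0,t}$ takes $M$ to $M_t$, and $g_tg_0^{-1}$ is the
required isotopy.
\end{proof}

The next lemma is a form of a theorem of Hudson and Zeeman \cite{HZ}.

\begin{lem}\label{linear}
Isotopic links are joined by a linear isotopy.
\end{lem}

\begin{proof}
If an $(n+1)$--ball $G$ meets $M$ in an $n$--ball $D\subset\partial G$, then
replacing $D$ by the rest of $\partial G$ is a \emph{cellular move}. The end
of a compactly supported PL isotopy is a product $h_1\cdots h_k$ of PL
homeomorphisms, each supported in a member of a given open cover
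\cite[Chapter VI]{H}. Use the cover by the complement of $M$ and the interiors
of balls $U$ for which $(U,U\cap M)$ is an unknotted pair. Such a $U$ contains
a ball $G$ with $D=U\cap M$ and with the rest of $\partial G$ in $\partial U$.
If $h_i$ is supported in $U$, the moves across $G$ and $h_iG$ take $M$ and
$h_iM$ to the same link. Applying $h_1\cdots h_{i-1}$, we join
$h_1\cdots h_{i-1}M$ to $h_1\cdots h_iM$ by two cellular moves.

It remains to treat a cellular move. Parametrize $G$ by a simplex, with $D$
corresponding to a facet. Cut the simplex by hyperplanes so that the
parametrization is affine on each piece. Choose a vertical direction, parallel
to none of the hyperplanes or facets, for which $D$ is the whole bottom of the
simplex. Order the pieces by the number of hyperplanes below them, and push
$D$ across them in this order. The pieces directly beneath a given piece come
before it. So at each step the current disc is a graph which contains the
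bottom of the next piece. Linear interpolation from the bottom of that piece
to its top is a linear isotopy.
\end{proof}

\begin{defn}[$L$--move]
Let $M$ be a closed braid and let $V=\pi^{-1}(\Pi)$, where $\Pi$ is a
2--dimensional linear subspace of $\R^{n+1}$. Let $\tau$ be an
$(n-1)$--simplex which meets $V$ transversally at an interior point $d$, and
let $a,b,b'\in V$. Suppose that $\tau*[a,b]$ and $\tau*[b,b']$ are
$(n+1)$--simplices which meet only in $\tau*b$, and that their union meets $M$
exactly in $\tau*a$. Replace
\[
 \tau*a=\partial\tau*[a,d]\qquad\text{by}\qquad
 \partial\tau*\bigl([a,b]\cup[b,b']\cup[b',d]\bigr).
\]
This is an \emph{$L$--move} if the result is a closed braid of degree one
greater. Braid isotopies and $L$--moves generate \emph{$L$--equivalence}.
\end{defn}

An $L$--move pushes $M$ across two simplices in turn, so it preserves the
isotopy class. For $n=1$ we have $\tau=d$, and the move is the combinatorial
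form of classical stabilization. We borrow the name from \cite{LR} because the
move may be made anywhere in the braid.

\begin{rem}\label{girdle}
Let $\xi\colon\R^{n+2}\to\R^{n-1}$ be linear with kernel $V$. Call a
polyhedron $R$ a \emph{girdle} of $V$ if $\xi/|\xi|$ maps it homeomorphically
onto $S^{n-2}$. An example is $\partial\tau$; for $n=1$ a girdle is empty. The
join $R*V$ is embedded, because $\xi((1-s)r+sv)=(1-s)\xi(r)$ determines $s$
and, if $s<1$, also $r$. If $\varrho$ is a top simplex of $R$ and $x,y\in V$,
the determinant of $\varrho*[x,y]$ is $\det(\xi\varrho)\det(\pi x,\pi y)$ in
suitable bases. The first factor has constant sign on $R$. So, for the
appropriate orientation of $\Pi$, the join of $R$ with an arc in $V$ is
positive exactly when the arc runs positively round $A$.
\end{rem}

\begin{thm}[Markov's theorem in dimension $n$]\label{main}
The natural map from $L$--equivalence classes of closed braids in $\R^{n+2}$
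to isotopy classes of links is a bijection.
\end{thm}

\section{The braiding process}

For a non-degenerate flat $E$ let $\phi_E\colon\R^{n+2}\to\R^2$ be an affine
map with zero set $E$. It maps $A$ injectively onto a line which misses the
origin. So distinct points of $A$ have linearly independent images.

A point $p$ outside the flat of a cell $c\subset M$ is \emph{free} for $c$ if
$(c*p)\cap M=c$. By openness, applied to $M\cup c*p$, this persists under
small motions of $p$ and small linear isotopies which are affine on $c$.

\begin{defn}
A \emph{sawtooth} $S$ on a negative cell $C\subset M$ is a dissection of $C$
into cells $c_i$, together with distinct points $p_i\in A$ such that $p_i$ is
free for $c_i$. The cones $c_i*p_i$ are the \emph{teeth} and the $p_i$ are the
\emph{tips}.
\end{defn}

Applying $\phi_E$, with $E$ the flat of $C$, we see that two teeth meet only
in $M$. Choose $\eps$ so that this property and freeness survive all motions
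of the tips by less than $\eps$. Within this distance choose \emph{displaced
tips} $p_i'$ such that $\pi p_i'$ is a negative multiple of $\pi o_i$, for
some interior point $o_i$ of $c_i$. To \emph{throw} $S$ is to replace each
$c_i=\partial c_i*o_i$ by $\partial c_i*p_i'$. We call the result $SM$.

Moving $o_i$ to $p_i'$ is a linear isotopy. It reverses the sign of every
simplex of $\partial c_i*o_i$, so all the new simplices are positive. Each
tooth raises the degree by one. Two choices of displaced tips are joined by a
segment of such choices.

\begin{lem}\label{count}
Let $E_1,\dots,E_m$ be non-degenerate flats, $J$ an open interval of $A$, and
$C$ any cell. Then $C$ has a dissection such that, for each of its cells $c$,
there is $p\in J$ with $(x,p]\cap E_i=\emptyset$ for all $x\in c$ and all $i$.
\end{lem}

\begin{proof}
Write $\phi_i=\phi_{E_i}$ and take $2m+1$ points $p\in J$. Cut $C$ by all the
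hyperplanes $\phi_i^{-1}(\R\,\phi_i(p))$. For a resulting cell $c$, the set
$\phi_i(c)$ lies in a closed sector between consecutive lines
$\R\,\phi_i(p)$. So it meets at most two of the open rays
$\R_{<0}\,\phi_i(p)$. Hence there is a $p$ whose ray is missed for every $i$.
But $(x,p]$ meets $E_i$ only if $\phi_i(x)$ lies on that ray.
\end{proof}

Take the $E_i$ to be the flats of a generic link, and move the tips slightly
to make them distinct. We find that every negative cell has a sawtooth with
tips in $J$.

\begin{lem}\label{avoid}
Let $C,C'$ be negative cells of a generic link $M$, with disjoint interiors.
Given finitely many sawteeth on $C$, there is a sawtooth on $C'$ whose teeth
meet theirs only in $M$.
\end{lem}

\begin{proof}
Let $\phi=\phi_E$, with $E$ the flat of $C$, and let $p_1<\dots<p_k$ be all
the given tips. The given teeth map to the segments $[0,\phi p_i]$. The plane
is covered by the $k-1$ closed sectors between consecutive segments, together
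with the two closed half-planes bounded by $\R\,\phi p_1$ and $\R\,\phi p_k$
which contain the two ends of $\phi A$. These regions are convex. The interior
of each misses the segments and contains the image of an interval of $A$.

Cut $C'$ by the hyperplanes $\phi^{-1}(\R\,\phi p_i)$. Each piece maps into
one region. Apply Lemma~\ref{count} to that piece, with the corresponding
interval. Then each segment $(x,p]$ maps into the interior of the region, and
so misses the given teeth.
\end{proof}

\begin{rems}\label{rems}
Both of the following are consequences of openness.

(1) If the teeth of several sawteeth meet only in $M$, then for small
displacements they can be thrown in any order, singly or in groups, with the
same result.

(2) Let $M_t$ be a linear isotopy which is affine on a negative cell $C$, and
let a sawtooth on $C$ be thrown at time $t_0$. For $t$ near $t_0$ the same
tips and displaced tips serve for the images of its cells, and the thrown
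links form a linear isotopy.
\end{rems}

The \emph{braiding process} for a generic link is as follows. Dissect its
negative part into cells $C_1,\dots,C_k$. Throw a sawtooth on one of them,
then a sawtooth of the new link on another, and so on. The remaining $C_i$ are
unaffected at each step, so after $k$ steps we have a closed braid. Any link
becomes generic after a small motion of its vertices. This proves the
surjectivity in Theorem~\ref{main}.

\begin{cor}[Alexander's theorem]
Every link is isotopic to a closed braid.
\end{cor}

\section{Proof of Theorem \ref{main}}

We first show that the braiding process assigns to each generic link $M$ a
well-defined $L$--equivalence class $\B(M)$. We then show that $\B$ is an
isotopy invariant. This proves injectivity, since the process leaves a closed
braid unchanged. The first lemma plays the part of Lemmas 4.1 and 4.2 of
\cite{LR}.

\begin{lem}\label{cut}
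Suppose that the negative part of a generic link is a single cell, carrying a
sawtooth with a tooth $c*p$. Cut $c$ by a hyperplane into cells $c',c''$. Let
$q\in A$ be free for $c''$ and different from all the tips. Then replacing
$c*p$ by $c'*p$ and $c''*q$ changes the resulting closed braid by an $L$--move
and braid isotopies.
\end{lem}

\begin{proof}
By throwing the other teeth first we may assume that $c$ is the whole negative
part. Write $c''=c\cap\{\ell\ge0\}$ with $\ell$ affine. Choose an
$(n-1)$--simplex $\tau\subset\{\ell>0\}$ in the interior of a facet of $c$,
and an interior point $d$ of $\tau$. Choose an interior point $o'$ of $c'$ and
interior points $x,o''$ of $c''$ so that $o',x,o'',d$ lie on a line in this
order. Use the displaced tips $p'=p-\eps\pi o'$ and $q'=q-\eps\pi o''$.

We shrink $c''$ to the simplex $\tau*x$. This simplex is
$c\cap\{\ell_1\ge0,\dots,\ell_n\ge0\}$, where the affine functions $\ell_i$
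vanish at $x$. They are positive at $o''$, hence negative at $o'$. Put
$\ell_{i,t}=(1-t)\ell+t\ell_i$ and
\[
 c'_t=\bigcup_i\bigl(c\cap\{\ell_{i,t}\le0\}\bigr),\qquad
 c''_t=c\cap\bigcap_i\{\ell_{i,t}\ge0\}.
\]
Then $c'_t$ is a union of cells with $o'$ in their interiors, and $c''_t$ is a
cell with $o''$ in its interior. Also $c''_t\subset c''$, since at a point of
$c$ where $\ell<0$ some $\ell_i$ is negative too. Replace $c$ by
\[
 \partial c'_t*p'\ \cup\ \partial c''_t*q'.
\]
All these simplices are positive, so we obtain closed braids $M_t$.

To see that they form a braid isotopy, write a cell with interior point $o$ as
$\bigcap\{\lambda_j\ge0\}$ with $\lambda_j(o)=1$, and call
$\max\{0,\min_j\lambda_j\}$ its tent function. Let $f''_t$ be the tent
function of $(c''_t,o'')$. Let $f'_t$ be the maximum over $i$ of the tent
functions of $(c\cap\{\ell_{i,t}\le0\},o')$. The new disc is the graph of
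\[
 \psi_t=f'_t\,(p'-o')+f''_t\,(q'-o''),
\]
and the two vectors are independent modulo the flat of $c$. So
Lemma~\ref{graph} applies, with $Z=c*p'\cup c''*q'$.

Now $M_0$ is the closed braid given by the cut sawtooth. The closed braid
$M_1$ is obtained from the one given by the uncut sawtooth by replacing
$\tau*p'$ by
\[
 \partial\tau*\bigl([p',x]\cup[x,q']\cup[q',d]\bigr).
\]
The projections of $p',x,q',d$ lie in the plane spanned by $\pi o'$ and
$\pi d$. The simplices $\tau*[p',x]\subset c*p'$ and
$\tau*[x,q']\subset c''*q'$ meet only in $\tau*x$, and their union meets the
uncut braid only in $\tau*p'$. The degree goes up by one. So this replacement
is an $L$--move.
\end{proof}

\begin{cor}\label{onecell}
If the negative part of a generic link is a single cell, any two sawteeth on
it give $L$--equivalent closed braids.
\end{cor}

\begin{proof}
Cut the cells of both sawteeth by the hyperplanes of all their facets, one cut
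at a time, taking each new tip close to the old one. By Lemma~\ref{cut} we may
thus assume that the dissections agree. After a small motion the sawteeth have
no tip in common. Now change the tips one at a time. To change the tip of $c$
from $p$ to $q$, cut $c$ in two and compare both $c*p$ and $c*q$ with the pair
$c'*p$, $c''*q$.
\end{proof}

\begin{lem}\label{diamond}
The class $\B(M)$ is independent of all choices. It is constant along a linear
isotopy through generic links.
\end{lem}

\begin{proof}
First fix the cells $C_1,\dots,C_k$ and use induction on $k$. The case $k=1$
is Corollary~\ref{onecell}. Once the class is well defined for $k$ cells,
repeated use of Remark~\ref{rems}(2) shows that it is locally constant, hence
constant, along a linear isotopy through generic links which is affine on
these cells.

Let $k\ge2$. For a sawtooth $S$ on some $C_i$, the class $\B(SM)$ is defined
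by induction, and does not depend on the displaced tips. If $S$ and $T$ lie on
different cells and their teeth meet only in $M$, then by
Remark~\ref{rems}(1)
\[
 \B(SM)=\B(TSM)=\B(STM)=\B(TM).
\]
Suppose that $S$ and $S'$ lie on the same cell. Lemma~\ref{avoid} gives a $T$
on another cell which avoids both, so $\B(SM)=\B(TM)=\B(S'M)$. If they lie on
different cells, take a $T$ which avoids $S$ on the cell of $S'$, and apply
the previous case to $T$ and $S'$. This completes the induction.

Two dissections of the negative part have a common refinement. We can braid
using the first dissection, with sawteeth whose cells refine the common
refinement. By Remark~\ref{rems}(1) this is also a braiding which uses the
refinement. So the dissection is irrelevant.
\end{proof}

We turn to isotopy invariance. By Lemma~\ref{linear} it is enough to consider
a path in the open set of linear embeddings of a triangulation. The
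non-generic embeddings lie on the hypersurfaces on which the determinant of
some $n$--simplex vanishes. By general position the path crosses these
finitely often. At each crossing exactly one $n$--simplex $c$ is degenerate,
and any $n$ of its vertices have independent projections. We make two
reductions.

\emph{We may assume that some $p\in A$ is free for $c$.} The flat of $c$ meets
$A$ in at most one point. Apply Lemma~\ref{count} to $c$, with the flats of
the other simplices and an interval $J$ which misses that point. This gives a
subdivision of the triangulation in which every $n$--simplex in $c$ has a free
point on $A$. That remains true in a small ball of linear embeddings of the
subdivision, and in this ball the simplices outside $c$ remain non-degenerate.
Replace the part of the path near the crossing by a path in general position
in the ball.

\emph{We may assume that all the other simplices are positive.} Let $C$ be a
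negative simplex. It meets the simplex $c*p$ in a common face, possibly empty.
So there is an affine function $\ell$ which vanishes on that face, is positive
at the other vertices of $C$, and is negative at the other vertices of $c*p$.
The face contains no segment parallel to $A$, so we can perturb $\ell$ to be
non-constant on $A$. Lemma~\ref{count}, with $J\subset\{\ell>0\}$, gives a
sawtooth on $C$ whose teeth meet $c*p$ only in $M$. Throw it, with
displacements so small that $p$ stays free, and continue with the next
negative simplex. By Remark~\ref{rems}(2) the same throws can be made on both
sides of the crossing, where they do not alter $\B$.

The following lemma therefore finishes the proof of Theorem~\ref{main}.

\begin{lem}
At a crossing with these two properties, $\B$ does not change.
\end{lem}

\begin{proof}
The projections of the vertices of $c$ span a hyperplane of $\R^{n+1}$. They
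satisfy one linear relation, whose coefficients are all non-zero. Let
$e\in\R^{n+1}$ lie outside that hyperplane. The two sides of the crossing are
locally connected, so we may choose any convenient path $M_t$ through it. We
write $c_t$ for the moving simplex.

\medskip
\emph{(i) The coefficients have the same sign.} Then $A$ meets $c$ in an
interior point $o$. Translate the vertices of $c$ by $te$, choosing the sign
of $e$ so that $c_t$ is positive for $t>0$. Put $p'=p+\delta e$ with
$\delta>0$ small, and replace $c_t$ by $\partial c_t*p'$. The determinants of
the new simplices do not depend on $t$. For $t>0$ they are positive, because
$\pi p'$ is a positive multiple of $\pi(o+te)$. So we have a braid isotopy.
For $t<0$ its stages are obtained by throwing $c_t*p$. For $t>0$ they are
braid isotopic to $M_t$, by moving $p'$ to $o+te$.

\medskip
\emph{(ii) Both signs occur.} Then $c=\alpha*\beta$, where the faces $\alpha$
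and $\beta$ have interior points $u$ and $u'$ whose projections lie on the
same open ray. Translate the vertices of $\beta$ by $te$. Put
\[
 u'_t=u'+te,\qquad R_t=\partial\alpha*\partial(\beta+te),\qquad
 V=\pi^{-1}\langle\pi u,e\rangle .
\]
Then $c_t=R_t*[u,u'_t]$. Modulo $V$, the faces $\alpha$ and $\beta$ are
simplices in complementary subspaces, each with the origin in its interior. So
$R_t$ is a girdle of $V$. Orient $\pi V$ as in Remark~\ref{girdle}, and choose
the sign of $e$ so that $(\pi u,e)$ is a positive basis. Then $c_t$ has the
sign of $t$.

For small $\delta>0$ put
\[
 b=p-\delta\,\pi u+\delta e,\qquad b'=p-\delta\,\pi u-\delta e .
\]
For all small $t$, the set $Z_t=c_t*[b,b']$ is an $(n+2)$--simplex which meets
$M_t$ only in $c_t$, and the path with vertices $u,b,b',u'_t$ runs positively
round $A$. Replace $c_t$ by the join of $R_t$ with this path. By
Remark~\ref{girdle} we obtain a linear isotopy of closed braids $M'_t$. It
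suffices to show that $M'_t$ represents $\B(M_t)$ for small $t\ne0$.

Let $t<0$. For small $\eta>0$ the point $p'=p-\delta\,\pi u+\delta\eta e$ of
$[b,b']$ is a displaced tip for the tooth $c_t*p$. Move $b'$ straight to $p'$,
and then move $b$ straight to the midpoint of $[u,p']$. The path stays
embedded and positive, and its join with $R_t$ stays in $Z_t$. This braid
isotopy ends at the link obtained by throwing $c_t*p$.

Let $t>0$, and drop $t$ from the notation. Let $d$ be the midpoint of
$[u,u']$. Let $\tau$ be a small $(n-1)$--simplex in the interior of $c$,
transverse to $[u,u']$, with $d$ in its interior. Subdivide $R$ so that $\xi$
maps each of its simplices into the cone on a face of $\xi(\partial\tau)$.
Move each vertex of $R$ straight to the point of $\partial\tau$ whose image
under $\xi$ lies on the same ray. This gives girdles $R^s\subset c$,
$0\le s\le1$, from $R$ to $\partial\tau$. Let $d^s$ move straight from $u'$ to
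$d$. In $M$ replace $R^s*[u,d^s]$ by
\[
 R^s*\bigl([u,b]\cup[b,b']\cup[b',d^s]\bigr).
\]
By Remark~\ref{girdle} the results are closed braids. Choose $y,y'$ so that
$u,y,y',d$ lie in this order on a line. The new disc is the graph of the map
which sends $y$ to $b-y$, sends $y'$ to $b'-y'$, vanishes on $R^s$, $u$ and
$d^s$, and is extended linearly over the joins. So Lemma~\ref{graph}, with
$Z=c*[b,b']$, shows that we have a braid isotopy. It starts at $M'$. It ends
at the result of the $L$--move on $M$ across $\tau*[u,b]$ and $\tau*[b,b']$.
\end{proof}

\subsection{Relative version}

Let $Y$ be a compact polyhedron contained in finitely many non-degenerate
flats, and let $W=\R^{n+2}\setminus Y$. For example, $Y$ can be a closed
braid, or any polyhedron of dimension at most $n$ in general position. So
every link complement is of this form. The following is the analogue of
\cite[Theorem 5.5]{LR}.

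\begin{thm}\label{rel}
Every link in $W$ is PL ambient isotopic in $W$ to a closed braid. Two closed
braids are PL ambient isotopic in $W$ if and only if they are related by
$L$--moves and braid isotopies, each supported in a PL ball in $W$.
\end{thm}

\begin{proof}
The `if' part follows from the Alexander trick. For the rest, apply
Lemma~\ref{linear} with a cover of $W$. Require the cone from a free point to
miss $Y$, and add the flats of $Y$ to the list whenever Lemma~\ref{count} is
used. The whole proof then takes place in $W$.

It remains to check the supports. A linear isotopy through closed braids can
be replaced by small motions of one vertex at a time, each supported in the
star of that vertex in an ambient triangulation. The other moves are supported
near a convex polytope, or near the union of two which meet in a common cell.
These polyhedra are collapsible, so they have ball neighbourhoods in $W$.
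\end{proof}

\subsection{Higher codimension}

\begin{thm}
Theorems \ref{main} and \ref{rel} hold for $n$--dimensional links in
$\R^{n+1}\times\R^k$, with axis $A=0\times\R^k$, for every $k\ge1$.
\end{thm}

\begin{proof}
The definitions of \S2 are unchanged. To define $\phi_E$, forget all but the
first coordinate of $\R^k$, and then apply the map of \S3 for the image of
$E$. This map vanishes on $E$, and it sends points of $A$ with different first
coordinates to independent vectors on a line. Only these properties were used.
So the proofs apply if tips are called distinct when their first coordinates
differ, and open subsets of $A$ take the place of intervals.
\end{proof}

\section{Extension to simple surface braids}

From now on $n=2$, and surfaces and isotopies are smooth. A \emph{half twist}
is a conjugate of $\sigma_1^{\pm1}$ in the braid group $B_m$. A \emph{braid
system} of degree $m$ is a sequence $(b_1,\dots,b_k)$ of half twists with
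product $1$. It is the monodromy of a closed braid in $\R^4$ with simple
branch points, its \emph{closure}. Consider the following moves.
\begin{itemize}
\item[(H)] Hurwitz move: replace $b_i,b_{i+1}$ by
$b_{i+1},\,b_{i+1}^{-1}b_ib_{i+1}$.
\item[(C)] Conjugate all entries by one element of $B_m$.
\item[(S)] Stabilization: pass to the system
$(b_1,\dots,b_k,\sigma_m,\sigma_m^{-1})$ of degree $m+1$.
\end{itemize}
Systems related by these moves and their inverses are \emph{equivalent}. It is
known that equivalent systems have isotopic closures, and that every oriented
surface link is isotopic to a closure \cite{K2}.

\begin{thm}[Algebraic Markov theorem for surfaces]\label{simple}
Braid systems with isotopic closures are equivalent.
\end{thm}

The closed braids of \S4 can have points of large local degree. We shall
repeat the argument with curved cells, arranged so that the local degree never
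exceeds three. The following elementary fact explains why this is enough.

\begin{lem}\label{three}
If the closure of $\beta\in B_3$ is the unknot, then any two factorizations of
$\beta$ into two half twists are related by Hurwitz moves.
\end{lem}

\begin{proof}
The usual map $B_3\to SL_2(\Z)$ identifies positive half twists with the
transvections along primitive vectors $\pm a$. If the factors have vectors
$a,a'$ and signs $\epsilon,\epsilon'$, then
$\operatorname{tr}\beta=2-\epsilon\epsilon'\det(a,a')^2$. The determinant of
the closure is $|2-\operatorname{tr}\beta|$. Hence $\det(a,a')=\pm1$, and the
pair is simultaneously conjugate to $(\sigma_1^\epsilon,\sigma_2^{\epsilon'})$.

After a Hurwitz move two factorizations have the same signs in the same order.
They then differ by conjugation by an element which commutes with $\beta$. In
$B_3/\text{centre}=\Z_2*\Z_3$ the image of $\beta$ either has order three, or
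has trace $3$ and is not a proper power. In both cases it generates its own
centralizer. Finally, conjugation by $\beta$ is the square of a Hurwitz move.
\end{proof}

\subsection{Braiding a smooth surface}

Use coordinates $(\rho,w)$ on $\R^4\setminus A=S^2\times\{(r,h):r>0\}$, and
identify $A$ with the line $r=0$ in the $w$--plane. Call a surface
$M\subset\R^4\setminus A$ \emph{generic} if the singularities of $\rho|M$ are
folds, cusps, and orientation-preserving branch points of the form $\rho=z^2$,
with $w=w_0+z$ or $w=w_0+\bar z$. Closures of braid systems may be taken to be
generic.

Let $N$ be the closure of the set where $\rho$ reverses orientation. Near a
point of $\partial N$ there are coordinates with
\[
 \rho=(s,g(s,u)),\qquad N=\{\partial g/\partial u\le0\}.
\]
Here $g=u^2$ at a fold, $g=u^3-su$ at an \emph{inner cusp}, and $g=su-u^3$ at
an \emph{outer cusp}. The map $\rho|N$ is locally injective except at outer
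cusps. Let $\kappa=\partial w/\partial u$, which is non-zero. Two nearby
points in one fibre have the same coordinate $s$, and
\begin{equation}\label{secant}
 w(s,u')-w(s,u)=(u'-u)(\kappa+o(1)).
\end{equation}

A \emph{dissection} is now a piecewise smooth trivalent graph which contains
$\partial N$ and divides $N$ into closed discs, the \emph{cells}, on each of
which $\rho$ is injective. Edges leave $\partial N$ transversally. One edge
leaves at each outer cusp, and none at an inner cusp. The two cells at an
outer cusp are called $c^-$ and $c^+$, in the order of increasing $u$.

A \emph{sawtooth} is a dissection with distinct tips $p_c\in A$, one for each
cell, satisfying the two conditions below. We write $v_c$ for the direction
from $w(x)$ to $p_c$.
\begin{itemize}
\item[(a)] The segments $(x,p_c]$, $x\in c$, miss $M$, and those belonging to
different cells miss one another.
\item[(b)] At a fold, $v_c$ is not the direction of $\kappa$. At a cusp it is
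not parallel to $\kappa$. At an outer cusp, the ray from $0$ in the direction
$v_{c^-}$ misses the ray from $\kappa$ in the direction $v_{c^+}$.
\end{itemize}
Together these conditions survive small deformations of the surface,
dissection and tips. For pairs of points which are not close this follows from
compactness. For close pairs it follows from (b) and \eqref{secant}.

Given a dissection $\D$, a \emph{partial sawtooth} consists of subdivisions of
some cells of $\D$, with tips satisfying (a) and (b).

\begin{lem}\label{extend}
A partial sawtooth extends over any further cell $C$ of $\D$. If two partial
sawteeth differ only in their choices on one cell of $\D$, they have a common
extension over $C$.
\end{lem}

\begin{proof}
It suffices to find, for each $x\in C$, an interval of tips which serve for a
neighbourhood of $x$ in $C$. We then take a fine subdivision of $C$ whose new
vertices avoid the old vertices and the cusps.

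The fibre through $x$ contains finitely many points of $M$ and finitely many
of the given segments. In both cases of the lemma, two distinct segments meet
at most in a common initial point. We need a segment from $x$ to $A$ which
otherwise misses all these and satisfies (b).

If some given segment starts at $x$, choose a tip near its tip. If $x$ is an
outer cusp and $C$ is on the side $c^+$, take the segment at $x$ which makes
the smallest angle with $\kappa$, and turn it slightly towards $\kappa$. On
the side $c^-$ use $-\kappa$.

Otherwise suppose that there are $k$ segments, with $j$ distinct initial
points. They cut the half-plane into $1+k-j$ regions. We use the standard
convex partition of computational geometry. At each initial point in turn, if
there is a reflex angle, prolong one segment backwards until it meets
something already drawn, or indefinitely. We obtain at most $k+1$ regions, all
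convex. The tips cut $A$ into $k+1$ intervals, and by convexity these belong
to different regions. So every region has one. Take a region whose closure
contains $w(x)$. All but finitely many points of its interval will do.
\end{proof}

We now \emph{throw} a sawtooth. Replace each cell $c$ by a copy of the
complementary disc $S^2\setminus\operatorname{int}\rho(c)$, glued along
$\partial c$. The result $\widehat M$ is homeomorphic to $M$, and $\rho$
becomes a branched covering $\widehat M\to S^2$. Call its local degree at a
point the \emph{weight}. At a point of the graph this is the local degree of
$\rho|M$ plus the number of cells there. So the weight is $2$ at the old
branch points, at inner cusps, and at vertices other than outer cusps.
Elsewhere it is $1$.

To extend $w$ over a new disc, parametrize it conformally by $|z|\le1$. Put
$w=p_c$ for $|z|\le1-\eps$ and interpolate linearly along radii. As
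$\eps\to0$, and after rescaling these collars, $(\rho,w)$ tends to a map which
by (a) embeds $\widehat M$ in $S^2\times\R^2$. So for small $\eps$ it can
identify only nearby points, hence only points near a branch point. Outside
small discs about the branch values we therefore obtain a map from $S^2$ to
the configuration space of the plane.

Over a point of $S^2$, the points of $M$, the segments and the tips form
finitely many disjoint trees. Surround these by disjoint discs $D_i$. Over a
small disc $B$ about the point, $\widehat M$ lies in the union of the
$B\times D_i$. If the tree in $D_i$ comes from a point $x$ of weight $k$, then
$\widehat M$ meets $\partial B\times D_i$ in a closed $k$--braid. This braid
is unknotted: it arises from the link of the smooth point $x\in M$ by throwing
its negative arcs across their teeth, as in \S3 with $n=1$. For $k=2$ it is
therefore a half twist. Half twists in different $D_i$ commute. Thus a
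sawtooth determines a braid system, up to (H) and (C).

At isolated moments we shall meet graphs with an extra edge at a vertex or
cusp, and surfaces with one of the singularities listed in \S\ref{moves}. The
construction and the local description apply to these as well, provided that
(a) holds.

\begin{lem}\label{cont}
Let $M$ move in $\R^4\setminus A$, and let the cells and tips of a sawtooth
move continuously with it, with $\rho$ injective on cells and with {\rm(a)}
satisfied. Allow finitely many exceptional moments as above, at which all
weights are at most $3$. Then the system changes only by {\rm(H)} and
{\rm(C)}.
\end{lem}

\begin{proof}
By Rad\'o's theorem \cite[Theorem 2.11]{P}, normalized Riemann maps converge
uniformly when the parametrized boundary curves do. So $\widehat M$ moves
continuously. Fix a moment, and choose discs $B$ about its branch values, with
discs $D_i$ as above. At nearby moments the map to configuration space changes
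by a homotopy outside the discs $B$.

Each non-empty piece $\widehat M\cap(B\times D_i)$ keeps a single boundary
circle, and the total Euler characteristic is constant. So each piece remains
a disc. If its degree is $k$, then at non-exceptional moments it has $k-1$
simple branch points. These factorize a fixed unknotted $k$--braid into $k-1$
half twists. Since $k\le3$, Lemma~\ref{three} shows that the factorization is
unique up to (H).
\end{proof}

\begin{lem}\label{birth}
Suppose instead that one cell, with tip $q$, shrinks to a point $x$. Suppose
that in the limit $x$ has weight $1$ for the remaining cells, and that $(x,q]$
misses $M$ and the other segments. Then, up to {\rm(H)} and {\rm(C)}, the
system before the limit is a stabilization of the limiting system.
\end{lem}

\begin{proof}
Outside a small disc $B$ about $\rho(x)$, the small cell only adds the
constant point $q$ to a configuration of $m$ points in $r\ge0$. Push $q$
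slightly into $r<0$. The old monodromy is then included in $B_{m+1}$ in the
standard way. Let $D$ be the disc round the tree which contains $[x,q]$. The
braid in $\partial B\times D$ is the trivial 2--braid. By the Riemann--Hurwitz
formula there are two branch points in $B\times D$, so their half twists are
$t$ and $t^{-1}$. The arc of $t$ follows the tree, and it crosses a line
separating $q$ from the other points just once. Hence $t^{\pm1}$ is conjugate
to $\sigma_m$ by an element of $B_m$. Move the pair to the end of the system
and conjugate.
\end{proof}

\begin{lem}
All sawteeth on a generic surface give equivalent systems.
\end{lem}

\begin{proof}
First cut a cell $c$ into $c'$ and $c''$ by a chord whose ends are not
vertices or cusps. Keep the tip on $c'$, and give $c''$ any admissible new
tip. Slide the chord so that $c''$ shrinks within itself to a point of
$\partial c$ which is not a vertex or cusp. Condition (a) persists. When an
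end of the chord passes a vertex or cusp, the weight there rises by one, so it
is at most $3$. By Lemmas \ref{cont} and \ref{birth} the cut is a
stabilization. As in Corollary~\ref{onecell}, it follows that an admissible
change of one tip is an equivalence. A trivalent subdivision of a cell into
discs can be made by adding chords one at a time, by an ear decomposition of
its graph. So subdivision, with new tips near the old ones, is an equivalence
too.

Next let two sawteeth refine $\D$ and differ only on one of its cells. Perturb
their graphs in that cell to be transverse, superimpose them, and add edges to
make all regions discs. Each crossing can be split into two trivalent vertices
by a small shift along either graph. In this way we get a subdivision of the
first graph and a subdivision of the second. The two are joined by a
deformation through the crossings, which have weight $3$. So Lemma~\ref{cont}
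and changes of tips show that the systems are equivalent.

Now let sawteeth $S,S'$ refine $\D$ and differ on at least two cells
$C_1,C_2$. Use induction on the number of cells on which they differ. By
Lemma~\ref{extend} there is a choice $T$ on $C_2$ which is compatible with
their common part and with both $S|C_1$ and $S'|C_1$. Complete the two
resulting partial sawteeth to $U$ and $U'$. Each of the pairs $(S,U)$,
$(U,U')$, $(U',S')$ differs on fewer cells. So the equivalence class depends
only on $\D$.

This class is unchanged by refining $\D$ and, by Lemma~\ref{cont}, by
deforming it. Two dissections can be deformed so that they agree near the
outer cusps and otherwise cross transversally. Superimpose them as before.
Lemma~\ref{extend} gives a sawtooth refining the superimposed graph, since
crossings do not affect its proof. The two ways of splitting the crossings
then give equivalent sawteeth, which refine the two dissections.
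\end{proof}

\subsection{Proof of Theorem \ref{simple}}\label{moves}

We have assigned to each generic surface an equivalence class $\B(M)$ of
systems. For the closure of a system it is the class of that system. By
Lemma~\ref{cont} it is constant along an isotopy through generic surfaces. We
show that it is constant along every isotopy.

\medskip
\emph{Removing the branch points.} At a branch point choose a segment to a new
tip $q$ which misses $M$ and the segments of a sawtooth, as in
Lemma~\ref{extend}. Rotate the coordinate $z$ so that this segment has
direction $1$. Perturb $\rho=z^2$ locally to $z^2+2t\bar z$, with $t>0$ small.
This creates a negative disc $|z|\le t$ with three inner cusps. If $z$ and
$z+\lambda v$ have the same image, where $|v|=1$ and $\lambda>0$, then
$z=-t\bar v/v-\lambda v/2$, so
\[
 |z|^2=t^2+\lambda^2/4+t\lambda\operatorname{Re}v^3 .
\]
Hence $\rho$ is injective on the disc, and the disc is a cell with admissible
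tip $q$.

Over the centre of its image the three positive points form a triangle. As we
move straight towards a cusp, two of them approach each other along a side.
Thus the old half twist $b$ is replaced by three half twists along the sides
of a triangle, with product $b$. Two of them have the sign of $b$. After
Hurwitz moves, and up to conjugation and mirror image, the triple is
$(\sigma_1,\sigma_2,y^{-1})$ with $y=\sigma_1^{\pm1}\sigma_2\sigma_1^{\mp1}$.
The lower signs give the product $\sigma_2^{-1}\sigma_1^2$. Its closure is a
Hopf link, so it is not a half twist. Therefore
$y=\sigma_2^{-1}\sigma_1\sigma_2$, and a Hurwitz move gives
$(\sigma_2,y,y^{-1})$.

The first entry is now $b$, and the arc of $y$ joins $q$ to an end of the arc
of $b$ without crossing it. In a disc with three marked points all such arcs
differ by powers of $b$. So, as in Lemma~\ref{birth}, the change is a
stabilization. We may therefore assume that our two surfaces have no branch
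points.

\medskip
\emph{Crossing the axis.} An isotopy in general position meets $A$ finitely
often, transversally. After modifying it by isotopies which preserve $A$, we
may assume that near each crossing, taken as origin, $M_t$ is the paraboloid
$y_3=y_1^2+y_2^2+t$ in $\R^3\times0$. We choose the direction of $y_3$, and of
time, so that the paraboloid is positive where $y_1^2+y_2^2>t$.

For small $t>0$ the negative cap is a cell with admissible tip $0$. Extend
this to a sawtooth. Throw the cap alone, push the new disc off the axis and
smooth it, keeping the rotational symmetry. The result is isotopic to $M_{-t}$
in $\R^4\setminus A$, by an isotopy of profile curves. The remaining teeth
form a sawtooth on it with the same system. So it is enough to treat isotopies
which miss $A$.

\medskip
\emph{Changes in the folds.} In a generic path of maps between surfaces the
singularities are folds and cusps, except at finitely many lips, beaks and
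swallowtail moments \cite{Ri}. In coordinates which depend on the time $t$,
these have the form $\rho=(s,g_t(s,u))$ with
$N=\{\partial g_t/\partial u\le0\}$. Up to reversing time there are the
following cases. In the first three we divide $N$ near the origin into two
small cells, as shown.
\[
\begin{array}{llll}
 & g_t & \text{divide along} & \text{weight at }t=0\\[2pt]
(1)& -u^3+(t\pm s^2)u & u=0 & 1\\
(2)& u^3-(t+s^2)u & s=0 & 3\\
(3)& u^4-tu^2+su & u=-\sqrt{\max(t,0)/6} & 2\\
(4)& u^3-(t-s^2)u & &
\end{array}
\]

In cases (1)--(3) each of the two cells meets each line $s=\text{const}$ in an
interval, on which $g_t$ is monotone. So $\rho$ is injective on it. The cells
vary continuously, and for $t\ne0$ they obey the rules for a dissection. At
$t=0$ give them two nearby admissible tips, in directions not parallel to
$\kappa$. In cases (1) and (3) order these tips so that the condition for an
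outer cusp in (b) holds. In case (2), $\rho$ is injective on the union of the
two cells, so no such condition is needed. Extend over the rest of $N$ by
Lemma~\ref{extend}. By \eqref{secant} and compactness, (a) and (b) persist for
small $t$. So Lemma~\ref{cont} shows that $\B$ does not change.

In case (4) a negative disc $3u^2+s^2\le t$ is born, and $\rho$ is injective
on it. At $t=0$ choose a sawtooth on the rest of $N$. As in
Lemma~\ref{extend}, choose a segment from the origin to a new tip which misses
$M$ and the other segments, and is not parallel to $\kappa$. By
\eqref{secant} this tip is admissible for the new disc when $t>0$ is small. By
Lemma~\ref{birth} the change is a stabilization.

Hence $\B$ is an isotopy invariant, and Theorem~\ref{simple} follows.
\hfill$\Box$

\end{document}
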